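\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\EMPH}[1]{\emph{#1}}

\title{Euclidean Emulators Below the Steiner Spanner Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$(1+\eps)$-emulator} of $n$ points in $\R^d$ is a weighted graph, possibly with extra vertices, that approximates every pairwise distance from above within a factor of $1+\eps$. When the extra vertices are points of $\R^d$ and the edges are segments, the worst-case number of edges is $\Theta_d(n\cdot\eps^{-(d-1)/2})$ [Le and Solomon, FOCS'19; Bhore and T\'oth, SIDMA'22]. In fixed dimension, no better bound was known even for extra vertices that have no location.

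We show that such vertices give a polynomial saving in every dimension $d\ge2$. For any fixed $\gamma>0$ we construct emulators with $O(n\cdot\eps^{-\kappa_d-\gamma})$ edges, where $\kappa_d=\frac{d(d-1)}{3d-1}$. The exponent drops from $1/2$ to $2/5$ in the plane, and from about $d/2$ to about $d/3$ in general. We prove that $\kappa_d$ is optimal for oblivious constructions, and that the exponent of any construction must grow linearly with $d$.

Our main tool is a shortest-path analogue of the fast Fourier transform: a directed graph with $O(m\log^4m)$ edges whose distances are exactly $(i-j)^2$ for $0\le i,j<m$. It also yields an exact algorithm for quadratic optimal transport on an $N$-point grid that runs in $N^{1+o(1)}$ time.
\end{abstract}

\section{Introduction}

Let $X$ be a set of $n$ points in $\R^d$, where $d\ge2$ is a constant. A \EMPH{$(1+\eps)$-emulator} of $X$ is an undirected graph $G$ with nonnegative edge lengths whose vertex set contains $X$, and whose shortest-path distance $\delta_G$ satisfies
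\[
\norm{p-q}\le\delta_G(p,q)\le(1+\eps)\norm{p-q}\qquad\text{for all }p,q\in X.
\]
Vertices outside $X$ are \EMPH{Steiner points}. If all vertices are points of $\R^d$ and all edges have their Euclidean lengths, then $G$ is a \EMPH{Steiner spanner}. If in addition there are no Steiner points, $G$ is a \EMPH{spanner}.

The worst-case size of both kinds of spanner is known. Without Steiner points it is $\Theta(n\eps^{-(d-1)})$~\cite{Cla87,LS19}. With Euclidean Steiner points it is $\Theta(n\eps^{-(d-1)/2})$~\cite{LS19,BT22}. Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than~\cite{CCL24} improved the Dumbbell Theorem~\cite{ADM95} by attaining both bounds with \emph{tree covers}, up to a factor of $\log(1/\eps)$. The optimality of their covers is derived from the spanner lower bounds.

The lower bound for Steiner spanners depends on the drawing: an edge has a direction, and can be useful only to pairs that are nearly parallel to it. An edge of an emulator has no direction. Chang et al.\ draw attention to this distinction and observe that no known tree cover profits from non-Euclidean Steiner points. We study the question for the bound on which the whole theory rests.

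\begin{quote}
Is $\eps^{-(d-1)/2}$ edges per point the cost of representing Euclidean distances by a graph, or only the cost of drawing that graph in $\R^d$?
\end{quote}

\subsection{Short Survey}

\paragraph{Non-Euclidean Steiner points.}
Andoni and Zhang~\cite{AZ23} showed that in \emph{high} dimension there are emulators with $n^{2-\Omega(\eps^3)}$ edges, whereas Steiner spanners need nearly $n^2$. See Krauthgamer and Petruschka~\cite{KP26} for later developments, including nearly tight bounds for directed graphs. These results give no saving for fixed $d$ and small $\eps$. In that regime the Steiner spanner of~\cite{LS19} is, to our knowledge, the sparsest known emulator. Recent work there concerns further properties, such as the absence of crossings~\cite{BKM26}.

\paragraph{Proximity algorithms.}
For bichromatic closest pair and related problems, Arya and Chan~\cite{AC14} reduced the exponent of $1/\eps$ from about $d/2$ to about $d/3$. They balance brute force against computations on grids, and our construction has a similar balance. The exponent was later reduced to about $d/4$~\cite{Cha17,AFM17}. These are algorithms and do not produce distance-preserving graphs.

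\paragraph{Distance transforms and transport.}
The values $\min_i\,(a_i+(i-j)^2)$, for all $0\le j<m$, can be computed in $O(m)$ time~\cite{AKM87,Luc97,FH12}. The known algorithms branch on the numbers $a_i$, so they cannot serve as a fixed network inside a flow computation. For quadratic transport on a $d$-dimensional grid with $N$ points, Auricchio, Bassetti, Gualandi, and Veneroni~\cite{ABGV18} move mass one coordinate at a time and obtain a network with $O(N^{1+1/d})$ edges. With the flow algorithm of~\cite{CKL22}, this takes $N^{1+1/d+o(1)}$ time.

\subsection{Main Results}

Throughout the paper, $\kappa_d:=d(d-1)/(3d-1)$.

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and $\gamma>0$. For every $0<\eps<1$, every set of $n$ points in $\R^d$ has a $(1+\eps)$-emulator with $O_{d,\gamma}(n\cdot\eps^{-\kappa_d-\gamma})$ edges.
\end{theorem}

The exponents of $1/\eps$ compare as follows.
\begin{center}
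\begin{tabular}{l|cccc}
 & $d=2$ & $d=3$ & $d=4$ & general $d$\\ \hline
Spanners (tight) & $1$ & $2$ & $3$ & $d-1$\\
Steiner spanners (tight) & $1/2$ & $1$ & $3/2$ & $(d-1)/2$\\
Emulators (this paper, up to $\gamma$) & $2/5$ & $3/4$ & $12/11$ & $\kappa_d<d/3$
\end{tabular}
\end{center}
The construction rests on the following exact statement. We write $[m]:=\{0,\dots,m-1\}$.

\begin{theorem}\label{thm:fft}
For every $m\ge2$ there is a directed acyclic graph with $m$ inputs, $m$ outputs, and $O(m\log^4m)$ edges in which the distance from input $i$ to output $j$ is exactly $(i-j)^2$, for all $i,j\in[m]$. Every path has $O(\log^2m)$ edges. The weights are integers of absolute value $O(m^3)$, and the graph can be built in $m\log^{O(1)}m$ time.
\end{theorem}

\subsubsection{Lower bounds}

The exponent $\kappa_d$ is the exact answer for constructions that route each pair without looking at the other points. It is enough to consider a single scale. Let $1/\eps$ be an integer, cut the cubes $[0,1]^d$ and $[3,4]\times[0,1]^{d-1}$ into cells of side $\eps$, and let $P$ and $Q$ be the two sets of cell centers.

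\begin{definition}
An \EMPH{oblivious scheme} is a $(1+\eps)$-emulator $U$ of $P\cup Q$, together with a fixed path $\pi(p,q)$ of length at most $(1+\eps)\norm{p-q}$ for each $(p,q)\in P\times Q$. Its \EMPH{output} on $X\subseteq P$ and $Y\subseteq Q$ is the union of the paths $\pi(p,q)$ over $X\times Y$. The scheme may depend on $|X|$ and $|Y|$.
\end{definition}

At a single scale, both the Steiner construction of~\cite{CCL24} and ours fix their routes in this way.

\begin{theorem}\label{thm:oblivious}
Let $n\le\eps^{-\kappa_d}$. For every oblivious scheme with $M$ vertices, there are $n$-point sets $X\subseteq P$ and $Y\subseteq Q$ on which the output has $\Omega_d(n^2/\log^2M)$ edges. This remains true if Steiner points of degree two are suppressed in the output.
\end{theorem}

So for $n=\lfloor\eps^{-\kappa_d}\rfloor$, a scheme of size polynomial in $1/\eps$ uses $\eps^{-\kappa_d+o(1)}$ edges per point. For arbitrary emulators we prove a weaker bound.

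\begin{theorem}\label{thm:general}
Fix $d\ge6$. For all sufficiently small $\eps$ and all $n\ge\eps^{-d}$, there are $n$ points in $\R^d$ for which every $(1+\eps)$-emulator has $\Omega_d\bigl(n\cdot\eps^{-\lfloor(d-2)/4\rfloor/4}\bigr)$ edges.
\end{theorem}

We do not know whether $\kappa_d$ is optimal among all emulators. Our graphs are not unions of few trees, and we do not claim smaller tree covers.

\paragraph{Optimal transport.}
Theorem~\ref{thm:fft} gives an almost-linear time algorithm for the exact $2$-Wasserstein distance between two images or histograms. For $N$-pixel images, the bound mentioned above is $N^{3/2+o(1)}$.

\begin{theorem}\label{thm:ot}
Fix $d\ge1$ and let $N=m^d$. Given two nonnegative integer mass distributions on $[m]^d$ with the same total mass $N^{O(1)}$, an optimal transport plan for the cost $\norm{x-y}^2$ can be computed exactly, with high probability, in $N^{1+o(1)}$ time.
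\end{theorem}

\subsection{Technical Highlights}

\subsubsection{Achieving the new exponent}

Let $k=d-1$, and consider two clusters at constant distance with $n$ points in total. A Steiner spanner joins every point to about $\eps^{-k/2}$ hubs halfway between the clusters.

\paragraph{Step 1: Reduce the problem to grids.}
We put the hubs at a small distance $\rho$ from the points. They must then form a finer grid, of spacing $\sqrt{\eps\rho}$, but each point needs only $(\rho/\eps)^{k/2}$ of them. There are $O(1/\rho)$ such grids, in parallel hyperplanes. If two grids can be connected at nearly constant cost per grid point, the total size is roughly
\[
n(\rho/\eps)^{k/2}+\rho^{-1}(\eps\rho)^{-k/2}.
\]
Balancing this against the trivial bound $n^2$ gives $\kappa_d$.

\paragraph{Step 2: Connect two grids.}
Consider first the matrix $(i-j)^2$ on $[m]\times[m]$, and cut it into blocks of side $\sqrt m$. Up to terms that depend only on the row or only on the column, all $m$ blocks are the same matrix. Giving each block its own recursive copy saves nothing. Instead, all blocks on an antidiagonal share \emph{one} copy. Sharing creates unintended paths between different blocks, but convexity makes those paths too long to matter. The edges into and out of the shared copies again form smaller instances of the problem. The recursion follows the index splitting of Cooley and Tukey~\cite{CT65} and uses a quadratic identity as in Bluestein~\cite{Blu70}, with convexity in the place of cancellation.

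The true distance between the grids is $\sqrt{1+\norm{x-y}^2}$, which is not quadratic. We match its Taylor series to any fixed order by placing polynomial vertex weights between a constant number of quadratic steps. This resembles the factorization of symplectic maps into simple kicks in accelerator optics~\cite{DA96}.

\subsubsection{Proving the lower bounds}

Two short paths through a common vertex can exchange their tails. This forces a monotonicity relation between their starting points and their directions. A volume argument, in the spirit of the cap coverings used in range searching~\cite{BCP93}, then shows that few starting points can each use one vertex for many directions. This gives Theorem~\ref{thm:oblivious}. For Theorem~\ref{thm:general} we encode Elekes's point-line configuration~\cite{Ele02}, over a number field, as the closest pairs between two sets. We then adapt Nechiporuk's argument for rectifier networks (see~\cite{JS13}).

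\subsection{Organization}

Section~\ref{sec:emulator} derives Theorem~\ref{thm:main} from a lemma about two parallel grids. Section~\ref{sec:grids} proves Theorem~\ref{thm:fft} and that lemma. Section~\ref{sec:lower} contains the lower bounds, and Section~\ref{sec:ot} the application to transport.

\section{Sparse Emulators for Euclidean Spaces}\label{sec:emulator}

Fix an integer $s\ge5$ and let $k:=d-1$. In this section and the next, hidden constants may depend on $d$ and $s$, and $\eps$ is smaller than a threshold depending on $d$ and $s$. We write points of $\R^d$ as $(t,x)\in\R\times\R^k$. Set
\[
\theta:=\eps^{1/s},\qquad \rho:=\eps^{k/(3d-1)},\qquad \sigma:=\sqrt{\eps\rho},\qquad D:=\eps^{-\kappa_d}.
\]
These parameters satisfy
\begin{equation}\label{eq:par}
\eps\le\sigma\le\rho\le\theta,\qquad \sigma^2/\rho=\eps,\qquad D=\rho^{-d}=(\rho/\sigma)^k .
\end{equation}

Some vertices of our graphs are points of $\R^d$, and we call them \EMPH{located}. A graph is \EMPH{safe} if the graph distance between any two located vertices is at least their Euclidean distance. A \EMPH{segment} is an edge of Euclidean length between located vertices.

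\begin{observation}\label{obs:safe}
A union of safe graphs that share only located vertices is safe.
\end{observation}

Indeed, cut any path at its located vertices and apply the triangle inequality.

\subsection{Reduction to a Partial Emulator}

\begin{lemma}[Partial emulator]\label{lem:partial}
Let $A$ and $B$ be finite sets within distance $\theta$ of $(-1,0)$ and $(1,0)$, respectively. There is a safe graph $G$ on a superset of $A\cup B$, with $O((|A|+|B|)\cdot D\log^4(1/\eps))$ edges, such that $\delta_G(a,b)\le\norm{a-b}+O(\eps)$ for all $a\in A$ and $b\in B$.
\end{lemma}

The lemma implies the main theorem through a standard net hierarchy, as in~\cite{CGMZ16}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_i=X$ whenever $2^i$ is at most the minimum distance in $X$. For larger indices, let $N_{i+1}$ be a maximal subset of $N_i$ with pairwise distances at least $2^{i+1}$. Join each point of $N_i\setminus N_{i+1}$ by a segment to a parent in $N_{i+1}$ at distance less than $2^{i+1}$. This uses $n-1$ edges. Write $N(\lambda):=N_{\lfloor\log_2\lambda\rfloor}$. Following parents, every point reaches an \emph{ancestor} in $N(\lambda)$ along a path of length at most $2\lambda$.

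\medskip\noindent\emph{Construction.}
For each scale $r\in2^{\Z}$, let $F:=N(\eps r)$ and $C:=N(\theta r/100)\subseteq F$. For $u\in C$, let $F_u$ be the set of points of $F$ whose ancestor in $C$ is $u$. Call $u,v\in C$ \emph{partners} if $r/2\le\norm{u-v}\le3r$. A similarity taking partners $u,v$ to $(-1,0),(1,0)$ takes $F_u,F_v$ to sets as in Lemma~\ref{lem:partial}. Add the corresponding rescaled graph for every pair of partners, with fresh Steiner points. The union is safe.

\medskip\noindent\emph{Stretch.}
Suppose $r\le\norm{p-q}<2r$. The ancestors of $p$ and $q$ in $C$ are partners. Their ancestors $p',q'$ in $F$ are therefore joined by a path of length $\norm{p'-q'}+O(\eps r)$. Adding the two parent paths gives length $\norm{p-q}+O(\eps r)$.

\medskip\noindent\emph{Size.}
By packing, each point of $C$ has $O(\theta^{-d})$ partners. Call $x\in F$ \emph{active} at scale $r$ if its ancestor in $C$ has a partner. We claim that there are $O(n\log(1/\eps))$ active points, summed over all scales.

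Each point of $X$ lies in $N(\eps r)\setminus N(16r)$ for $O(\log(1/\eps))$ scales $r$, so it remains to count active points $x\in N(16r)$. Such a point is its own ancestor in $C$, and has a partner within distance $3r$. This partner lies in $N(\eps r)\setminus N(16r)$. Different choices of $x$ have different partners, since $N(16r)$ is $16r$-separated. The claim follows.

The graph thus has $O(nD\eps^{-d/s}\log^5(1/\eps))$ edges. Choose $s>d/\gamma$, and divide $\eps$ by a suitable constant.
\end{proof}

\subsection{Partial Emulator from Parallel Grids}

Let $\Lambda:=\sigma\Z^k\cap[-2\theta,2\theta]^k$. The next lemma is proved in Section~\ref{sec:grids}. It is the only place where we use Steiner points without a location.

\begin{lemma}[Grid lemma]\label{lem:grid}
For every $h\in[1/2,2]$ there is a safe graph $G$ with located vertices $\{0,h\}\times\Lambda$ and $O(\sigma^{-k}\log^4(1/\eps))$ edges, such that for all $x,y\in\Lambda$,
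\[
\delta_G\bigl((0,x),(h,y)\bigr)\le\sqrt{h^2+\norm{x-y}^2}+O(\eps).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:partial}]
If $|A|+|B|\le D$, take all segments between $A$ and $B$. Otherwise, proceed as follows.

For every multiple $\tau$ of $\rho$ with $1/2\le|\tau|\le2$, connect the grid $\{\tau\}\times\Lambda$ to the central grid $\{0\}\times\Lambda$ using Lemma~\ref{lem:grid}. By~\eqref{eq:par}, this takes
\[
O(\rho^{-1}\sigma^{-k}\log^4(1/\eps))=O(D^2\log^4(1/\eps))
\]
edges, which is within the budget. For $a=(t,x)\in A$, let $\tau_a$ be the multiple of $\rho$ in $[t+\rho,t+2\rho)$. Join $a$ by segments to all points $(\tau_a,z)$ with $z\in\Lambda$ and $\norm{z-x}\le(1+\sqrt k)\rho$. There are $O((\rho/\sigma)^k)=O(D)$ of them. Treat each $b\in B$ symmetrically. The graph is safe by Observation~\ref{obs:safe}.

To bound the stretch, fix $a\in A$ and $b\in B$. Let $c_0=a$ and $c_4=b$, and let $c_1,c_2,c_3$ be the points where the segment $ab$ meets the hyperplanes $t=\tau_a$, $t=0$, and $t=\tau_b$. Move each of these three points to a nearest grid point $c_i+e_i$ in its hyperplane, and set $e_0=e_4=0$. Then $\norm{e_i}\le\sqrt k\sigma$. The segment $ab$ has slope at most $2\theta\le1/2$ relative to the $t$-axis. Hence $a$ is adjacent to $c_1+e_1$, and $b$ is adjacent to $c_3+e_3$.

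The vectors $v_i:=c_i-c_{i-1}$ have length at least $\rho$ and a common unit direction $\xi$. For any vector $e$,
\[
\norm{v_i+e}\le\frac{\norm{v_i+e}^2+\norm{v_i}^2}{2\norm{v_i}}\le\norm{v_i}+\ip{\xi}{e}+\frac{\norm e^2}{2\rho}.
\]
Apply this with $e=e_i-e_{i-1}$ and sum over $i$. The linear terms cancel, so the polygonal path through the points $c_i+e_i$ has length at most $\norm{a-b}+O(\sigma^2/\rho)=\norm{a-b}+O(\eps)$. Replacing its two middle segments by paths from Lemma~\ref{lem:grid} adds $O(\eps)$.
\end{proof}

\section{Emulating Two Parallel Grids}\label{sec:grids}

A \EMPH{network} is a directed acyclic graph with real weights, a set of inputs with no incoming edges, and a disjoint set of outputs with no outgoing edges. It \EMPH{computes} the matrix of distances from inputs to outputs. Its \EMPH{size} is its number of edges, and its \EMPH{depth} is the largest number of edges on a path.

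Without increasing size or depth, we can pass to a submatrix, multiply the matrix by a positive number, or add \EMPH{potentials}, meaning terms of the form $f(\text{input})+g(\text{output})$. Potentials are added to the edges at the inputs and outputs. Identifying the outputs of one network with the inputs of another computes the $(\min,+)$ product of their matrices.

\subsection{A Network for the Squared Distance}

\begin{proof}[Proof of Theorem~\ref{thm:fft}]
The matrices $(i-j)^2$, $-2ij$, and $-(i+j)^2$ differ only by potentials. Call a network for any one of them on $[m]\times[m]$ a \emph{transform of order $m$}. For $m=2$ we use the complete bipartite graph. For $m\ge3$ we build a network for $-(i+j)^2$ from transforms of order $h:=\lceil\sqrt m\rceil$.

Write $i=hI+u$ and $j=hJ+w$ with $I,J,u,w\in[h]$. For each $\alpha,\beta\in\{0,1\}$ we build a separate network for the inputs with $I\equiv\alpha$ and the outputs with $J\equiv\beta\pmod2$. The four networks share only inputs and outputs. Fix $\alpha,\beta$, and let
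\[
Z:=\{h(\alpha+\beta+1)+2h\ell:\ell\in[h]\}.
\]
Create vertices $(z,u)$ and $(z,w)'$ for all $z\in Z$ and $u,w\in[h]$, and connect them in three stages.
\begin{enumerate}
\item For each $u$, connect the inputs $i=hI+u$ to the vertices $(z,u)$, $z\in Z$, by a network computing $z^2-2zi$.
\item For each $z$, connect the vertices $(z,u)$, $u\in[h]$, to the vertices $(z,w)'$, $w\in[h]$, by a network computing $-(u+w-h)^2$.
\item For each $w$, connect the vertices $(z,w)'$, $z\in Z$, to the outputs $j=hJ+w$ by a network computing $-2zj$.
\end{enumerate}
In stages 1 and 3, both variables range over arithmetic progressions with difference $2h$ and at most $h$ terms. Up to potentials, each of these networks is a transform of order $h$ multiplied by $4h^2$. Up to potentials, each network in stage 2 is a transform of order $h$.

\medskip\noindent\emph{Correctness.}
A path from $i$ to $j$ passes through $(z,u)$ and $(z,w)'$ for a single $z\in Z$, where $u$ and $w$ are the remainders of $i$ and $j$. For a given $z$, the shortest such path has weight
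\begin{equation}\label{eq:key}
z^2-2zi-(u+w-h)^2-2zj=-(i+j)^2+\bigl[(i+j-z)^2-(u+w-h)^2\bigr].
\end{equation}
Since $I+J\equiv\alpha+\beta\pmod 2$, we have $i+j-z\equiv u+w-h\pmod{2h}$. Moreover $|u+w-h|\le h$, so $u+w-h$ has the smallest absolute value in its residue class. The bracket in~\eqref{eq:key} is therefore nonnegative. It is zero for $z=h(I+J+1)$, which belongs to $Z$. Thus the distance is exactly $-(i+j)^2$.

\medskip\noindent\emph{Size.}
Let $S(m)$, $H(m)$, and $W(m)$ bound the size, depth, and absolute weights. We used $12h$ transforms of order $h$, so
\[
\frac{S(m)}{m}\le12\cdot\frac{h^2}{m}\cdot\frac{S(h)}{h},\qquad H(m)\le3H(h),\qquad W(m)\le4h^2W(h)+O(m^2).
\]
The recursion has $\log_2\log_2m+O(1)$ levels. The product of the factors $h^2/m\le(1+m^{-1/2})^2$ over all levels is bounded by a constant. Hence $S(m)=O(m\log^{\log_212}m)$, $H(m)=O(\log^{\log_23}m)$, and $W(m)=O(m^2\log^2m)$. All multipliers and potentials are integers. Each edge is modified $O(1)$ times per level, which gives the running time.
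\end{proof}

\begin{corollary}\label{cor:product}
For any constant $k\ge1$ and any $c_1,\dots,c_k>0$, the matrix $\sum_ic_i(x_i-y_i)^2$ on $[m]^k\times[m]^k$ is computed by a network of size $O(m^k\log^4m)$ and depth $O(\log^2m)$.
\end{corollary}

\begin{proof}
As in~\cite{ABGV18}, change one coordinate at a time. Stage $i$ places one scaled transform on each of the $m^{k-1}$ lines parallel to the $i$th axis.
\end{proof}

\subsection{From the Squared Distance to the Distance}

\begin{lemma}\label{lem:lens}
There are an integer $N$, positive definite diagonal matrices $M_1,\dots,M_{N+1}$, and polynomials $V_1,\dots,V_N$ on $\R^k$, depending only on $k$ and $s$, with the following property. For $z=(z_1,\dots,z_N)$, $z_0:=x$, and $z_{N+1}:=y$, put
\[
\mathcal A(x,z,y):=\frac12\sum_{\ell=1}^{N+1}(z_\ell-z_{\ell-1})^{\!\top}M_\ell(z_\ell-z_{\ell-1})+\sum_{\ell=1}^NV_\ell(z_\ell).
\]
For all sufficiently small $\eta>0$ and all $x,y\in[-2\eta,2\eta]^k$, the minimum of $\mathcal A(x,\cdot,y)$ over $[-4\eta,4\eta]^{kN}$ is attained in $[-3\eta,3\eta]^{kN}$ and equals
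\[
\sqrt{1+\norm{x-y}^2}-1+O(\eta^{s+1}).
\]
\end{lemma}

\begin{proof}
Let $N:=(s+1)^k$ and choose $0<u_1<\dots<u_N<1$. Let $T_\ell$ be the diagonal matrix with entries $t_{\ell,i}:=u_\ell^{(s+1)^{i-1}}$ for $1\le i\le k$, and let $T_0:=0$ and $T_{N+1}:=I$. The entries increase with $\ell$, so $M_\ell:=(T_\ell-T_{\ell-1})^{-1}$ is positive definite. If all $V_\ell$ are zero, the minimizer is
\[
z^0_\ell:=x+T_\ell(y-x),
\]
and the minimum is $\norm{x-y}^2/2$.

Suppose now that the $V_\ell$ have only terms of degree at least three. Write $R:=\norm x+\norm y$. The Hessian of $\mathcal A$ in $z$ does not depend on $x,y$ and is positive definite at the origin. So $\mathcal A$ is strictly convex in $z$ on a fixed cube around the origin. By the implicit function theorem, for small $R$ it has a critical point $z^V(x,y)$ in that cube, which is smooth in $(x,y)$ and satisfies $z^V=z^0+O(R^2)$. Each coordinate of $z^0_\ell$ lies between the corresponding coordinates of $x$ and $y$. This proves the assertion about where the minimum is attained. The minimum value $S_V(x,y)$ is smooth and equals $\norm{x-y}^2/2+O(R^3)$.

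\medskip\noindent\emph{Effect of a correction.}
Let $U_1,\dots,U_N$ be homogeneous polynomials of degree $e\ge3$. Evaluating each of the two objectives at the minimizer of the other gives
\[
\sum_\ell U_\ell(z_\ell^{V+U})\le S_{V+U}-S_V\le\sum_\ell U_\ell(z_\ell^V).
\]
Both minimizers are $z^0+O(R^2)$. Therefore
\begin{equation}\label{eq:perturb}
S_{V+U}=S_V+\sum_\ell U_\ell(z^0_\ell)+O(R^{e+1}).
\end{equation}

\medskip\noindent\emph{Every correction is available.}
We claim that for $e\le s$, the sum in~\eqref{eq:perturb} can be any homogeneous polynomial of degree $e$ in $x$ and $v:=y-x$. Take a multi-index $a$ with $|a|=e$, and let $U_\ell(z)=c_\ell z^a$. Then
\[
\sum_\ell U_\ell(z_\ell^0)=\sum_{b\le a}\binom ab\Bigl(\sum_\ell c_\ell u_\ell^{\nu(b)}\Bigr)x^{a-b}v^b,
\qquad\text{where }\nu(b):=\sum_ib_i(s+1)^{i-1}.
\]
The exponents $\nu(b)$ are distinct elements of $[N]$. Since the Vandermonde matrix is invertible, the $c_\ell$ can be chosen to isolate any one monomial $x^{a-b}v^b$. All monomials of degree $e$ have this form, and the claim follows by linearity.

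For $V=0$, the function $S_V$ agrees with $\sqrt{1+\norm{x-y}^2}-1$ through degree two. For $e=3,\dots,s$ in turn, use~\eqref{eq:perturb} to cancel the degree-$e$ Taylor term of the difference. Lower-degree terms are unaffected, so the final difference is $O(R^{s+1})$.
\end{proof}

\subsection{Making the Network Undirected}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Put $E(x,y):=\sqrt{h^2+\norm{x-y}^2}-h$ and $\Lambda':=\sigma\Z^k\cap[-4\theta,4\theta]^k$. Apply Lemma~\ref{lem:lens} with $\eta=\theta/h$ to the function $h\cdot\mathcal A(x/h,z/h,y/h)$. For $x,y\in\Lambda$, its minimum over $z\in[-4\theta,4\theta]^{kN}$ is $E(x,y)+O(\theta^{s+1})$. The minimum is attained at a critical point in $[-3\theta,3\theta]^{kN}$, and the second derivatives are bounded. Restricting every $z_\ell$ to $\Lambda'$ thus raises the minimum by $O(\sigma^2)$. Both errors are $O(\eps)$.

The restricted minimum is a $(\min,+)$ product of $N+1$ scaled matrices from Corollary~\ref{cor:product}, with potentials. After adding a constant of order $\eps$, we obtain a network from $\Lambda$ to $\Lambda$ of size $O(\sigma^{-k}\log^4(1/\eps))$ and depth $H=O(\log^2(1/\eps))$. Its matrix $E'$ satisfies
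\[
0\le E\le E'\le E+O(\eps).
\]
Delete all vertices that lie on no path from an input to an output.

We first make the weights nonnegative. Let $\varphi(v)$ be the distance to $v$ from the nearest input. Add $\varphi(u)-\varphi(v)$ to the weight of every edge $(u,v)$, which makes it nonnegative. Then add $\varphi(y)\ge0$ to every edge entering an output $y$. Since $\varphi$ vanishes at the inputs, the weight of each path from an input to an output is unchanged.

Next we remove the directions. Give each output the level $\lambda=H$. Give each other vertex $v$ the level $\lambda(v)$ equal to the largest number of edges on a path ending at $v$. Inputs have level zero, and every edge raises the level by at least one. Add $(\lambda(v)-\lambda(u))\cdot h/H$ to the weight of each edge $(u,v)$, and regard the edge as undirected. Locate input $x$ at $(0,x)$ and output $y$ at $(h,y)$.

The shortest forward path from $x$ to $y$ has length $h+E'(x,y)$, which gives the required upper bound. It remains to check safety.
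\begin{itemize}
\item A forward path from $x$ to $y$ has length at least $h+E(x,y)$, the Euclidean distance.
\item A path from $x$ to $y$ that uses some edge backward has length at least $h+2h/H$. This exceeds $h+E(x,y)=h+O(\theta^2)$.
\item A path between two distinct inputs, or two distinct outputs, has length at least $2h/H$. This exceeds their Euclidean distance, which is $O(\theta)$.
\end{itemize}
The last two comparisons hold because $\theta H\to0$ as $\eps\to0$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Hidden constants in this section depend only on $d$, and $k=d-1$ as before.

\subsection{Oblivious Schemes}

Fix an oblivious scheme $U$. For a vertex $u$ and a point $p\in P$, let $w_u(p)$ be the fraction of points $q\in Q$ for which $\pi(p,q)$ passes through $u$.

\begin{lemma}\label{lem:few}
For every vertex $u$ and every $w>0$, there are $O(w^{-2-2/k})$ points $p\in P$ with $w_u(p)\ge w$.
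\end{lemma}

\begin{proof}
For each such $p$, let $W_p$ be the set of unit vectors $(p-y)/\norm{p-y}$, where $y$ ranges over the closed cells of all $q$ with $u\in\pi(p,q)$. These cells have total volume at least $w$ and lie within constant distance of $p$. So $W_p$ has spherical measure $\Omega(w)$. Let $H_p$ be its convex hull.

\medskip\noindent\emph{Monotonicity.}
If $\pi(p,q)$ and $\pi(p',q')$ both contain $u$, exchange their tails at $u$. Distances in $U$ are at least the Euclidean ones, so for all $y$ and $y'$ in the cells of $q$ and $q'$,
\[
\norm{p-y'}+\norm{p'-y}\le\norm{p-y}+\norm{p'-y'}+O(\eps).
\]
Let $\xi\in W_p$ and $\xi'\in W_{p'}$ be the corresponding unit vectors. We have $\norm{p'-y}\ge\norm{p-y}+\ip{\xi}{p'-p}$ and $\norm{p-y'}\ge\norm{p'-y'}+\ip{\xi'}{p-p'}$. Hence, for a constant $C\ge1$,
\begin{equation}\label{eq:monotone}
\ip{\xi-\xi'}{p'-p}\le C\eps .
\end{equation}
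By taking convex combinations, this holds for all $\xi\in H_p$ and $\xi'\in H_{p'}$.

\medskip\noindent\emph{Volume of the hulls.}
Let $g$ be the point of $H_p$ nearest the origin, and put $h_p:=1-\norm g$. The set $W_p$ has two points at distance $\Omega(w^{1/k})$, and their midpoint shows that $h_p=\Omega(w^{2/k})$. The hull $H_p$ contains the cone over $W_p$ with apex $g$, whose volume is
\[
\frac1d\int_{W_p}\ip{\xi-g}{\xi}\,d\xi=\Omega(wh_p).
\]

\medskip\noindent\emph{Counting.}
Fix a power of two $h$, and consider the points $p$ with $h\le h_p<2h$. By John's theorem, each $H_p$ contains an ellipsoid $c_p+2E_p$, where $E_p$ is centered at the origin and has volume $V=\Theta(wh)$. The smaller ellipsoids $c_p+E_p$ all lie in the shell $1-2h\le\norm\xi\le1$, which has volume $O(h)$.

Suppose that $\xi$ lies in both $c_p+E_p$ and $c_{p'}+E_{p'}$. Then $\xi+E_p\subseteq H_p$ and $\xi\in H_{p'}$, so~\eqref{eq:monotone} gives $\ip{e}{p'-p}\le C\eps$ for all $e\in E_p$. That is, $p'-p$ lies in $C\eps$ times the polar of $E_p$. This is an ellipsoid of volume $O(\eps^d/V)$ whose semi-axes are all at least $\eps$. It contains $O(1/V)$ points of $\eps\Z^d$.

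Every $\xi$ is therefore covered by $O(1/V)$ of the ellipsoids $c_p+E_p$. Comparing volumes, the number of points $p$ under consideration is $O(h/V^2)=O(1/(w^2h))$. Summing over the powers of two $h=\Omega(w^{2/k})$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oblivious}]
Choose $X\subseteq P$ and $Y\subseteq Q$ uniformly at random among sets of size $n$. Let $n_u(p)$ count the points $q\in Y$ with $u\in\pi(p,q)$. Call $p$ \emph{heavy} at $u$ if $w_u(p)\ge1/n$. By Lemma~\ref{lem:few}, the expected number of points of $X$ that are heavy at $u$ is
\[
O(n\cdot\eps^d\cdot n^{2+2/k})=O(1),
\]
because $\kappa_d\cdot(3+2/k)=d$.

A random $n$-subset has at least $K$ elements in a set of density $\mu$ with probability at most $(n\mu)^K/K!$. Take $K=\Theta(\log M)$ large enough. A union bound over $O(M^2)$ events gives a choice of $X$ and $Y$ such that:
\begin{enumerate}
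\item at each vertex, fewer than $K$ points of $X$ are heavy; and
\item if $p$ is not heavy at $u$, then $n_u(p)<K$.
\end{enumerate}

If $n<K$ the bound is trivial. Otherwise, take $(p,q)\in X\times Y$ and follow $\pi(p,q)$ in the output, with or without suppression. Let $u$ be the last vertex before $q$ with $n_u(p)\ge K$. It exists because $n_p(p)=n$. Charge the pair to the next edge $(u,u')$, in the direction of travel.

Given $(u,u')$, the point $p$ is heavy at $u$, so there are fewer than $K$ choices for it. Given $p$, either $q=u'$, or $q$ is one of $n_{u'}(p)<K$ points. Each directed edge thus receives at most $K^2$ charges, and the output has at least $n^2/(2K^2)$ edges.
\end{proof}

\paragraph{Tightness.}
For $n\le D$, direct segments use at most $nD$ edges. For $n>D$, split $P$ and $Q$ into $O(\theta^{-d})$ pieces of diameter at most $\theta$. For each pair of pieces, use the grid construction from the proof of Lemma~\ref{lem:partial}, with $\eps$ divided by a constant. Each route there depends only on its two endpoints. Adding all remaining segments, which no route uses, makes the graph an emulator of $P\cup Q$. This is an oblivious scheme with polynomially many vertices. For large enough $s$, its output has $O(n\eps^{-\kappa_d-\gamma})$ edges.

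\subsection{Arbitrary Emulators}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $r:=\lfloor(d-2)/4\rfloor$. Fix a totally real number field of degree $r$, such as a suitable subfield of a real cyclotomic field. Its $r$ real embeddings identify its ring of integers with a lattice in $\R^r$ on which multiplication is coordinatewise. Every nonzero element has Euclidean length at least $1$, since the product of its coordinates is a nonzero integer. Let $\mathcal O(N)$ be the set of elements whose coordinates all lie in $[-N,N]$. It has $\Theta(N^r)$ elements.

Consider the points $(u,v)\in\mathcal O(N)\times\mathcal O(2N^2)$ and the lines $v=au+b$ with $(a,b)\in\mathcal O(N)\times\mathcal O(N^2)$. There are $\Theta(N^{3r})$ points and lines, and $\Theta(N^{4r})$ incidences. Two distinct points lie on at most one common line.

\medskip\noindent\emph{Embedding.}
Associate with a point and a line the following vectors in $\R^{4r}$:
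\[
x:=\bigl(v,\ uv/N,\ u^2,\ uN\bigr),\qquad y:=\bigl(b,\ aN,\ -a^2/2,\ -ab/N\bigr).
\]
All coordinates are $O(N^2)$, and $\norm{v-au-b}^2=\norm v^2+\norm b^2-2\ip xy$. For a sufficiently large $R=\Theta(N^4)$, define \emph{left} and \emph{right terminals} in $\R^{4r+2}\subseteq\R^d$ by
\[
p:=\Bigl(x,\ \sqrt{R+\norm v^2-\norm x^2},\ 0\Bigr),\qquad
q:=\Bigl(y,\ 0,\ \sqrt{R+\norm b^2-\norm y^2}\Bigr).
\]
Then $\norm{p-q}^2=2R+\norm{v-au-b}^2$. Choose $N=\Theta(\eps^{-1/4})$ so that $16R\eps\le1$, and put $L:=\sqrt{2R}$. Incident pairs are at distance exactly $L$. All other left-right pairs are at distance at least $\sqrt{2R+1}>(1+3\eps)L$. Distinct terminals on the same side are at distance at least $1>\eps L$.

\medskip\noindent\emph{Counting edges.}
Let $G$ be a $(1+\eps)$-emulator. For a vertex $z$, let $f(z)$ be its distance in $G$ to the nearest left terminal. Let $A(z)$ be the set of left terminals within distance $f(z)+\eps L$ of $z$. Define $g(z)$ and $B(z)$ in the same way for right terminals. Note that $f(z)+g(z)\ge L$.

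Suppose that $z$ lies on a shortest path between an incident pair $p,q$. This path has length at most $(1+\eps)L$. It follows that $p\in A(z)$, $q\in B(z)$, and $f(z)+g(z)\le(1+\eps)L$. All pairs in $A(z)\times B(z)$ are then within distance $(1+3\eps)L$, so they are all incident. Hence $|A(z)|=1$ or $|B(z)|=1$.

We have $A(p)=\{p\}$ and $B(q)=\{q\}$. Let $z'$ be the first vertex after $p$ on the path with $|B(z')|=1$, and let $z$ precede it. Then $A(z)=\{p\}$ and $B(z')=\{q\}$, so the directed edge $(z,z')$ determines the pair. Thus $G$ has $\Omega(N^{4r})$ edges, which is $\Omega(N^r)=\Omega(\eps^{-r/4})$ per terminal.

For general $n$, take as many far-apart copies as fit, and add the remaining points arbitrarily. The same argument applies to the terminals of all copies together.
\end{proof}

\section{Application to Optimal Transport}\label{sec:ot}

We use the following result of Chen, Kyng, Liu, Peng, Probst Gutenberg, and Sachdeva~\cite{CKL22}. In a directed graph with $E$ edges and polynomially bounded integer demands, capacities, and costs, an exact minimum-cost flow can be computed with high probability in $E^{1+o(1)}$ time.

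\begin{proof}[Proof of Theorem~\ref{thm:ot}]
Build the network of Corollary~\ref{cor:product} for $\norm{x-y}^2$ on $[m]^d\times[m]^d$. It has $O(N\log^4N)$ edges and polynomially bounded integer weights. Put the first distribution on the inputs as supplies, and the second on the outputs as demands. Give every edge capacity equal to the total mass.

Routing a transport plan along shortest paths gives a flow of the same cost. Conversely, every feasible flow decomposes into paths from inputs to outputs, since the network is acyclic. Each path from $x$ to $y$ costs at least $\norm{x-y}^2$, so the decomposition gives a plan of no greater cost. The two optima are therefore equal, and a minimum-cost flow is found in $N^{1+o(1)}$ time.

To extract the plan, repeatedly follow edges of positive flow from an input to an output, and subtract the smallest flow value on that path. Each step takes $O(\log^2N)$ time and empties an edge.
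\end{proof}

\end{document}
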